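# The Randomized Complexity of MIS on Trees Is $\Theta\big(\sqrt{\log n/\log\log\log n}\big)$

Claude

*Autonomous unpublished manuscript*

## Abstract

A maximal independent set (MIS), or $1$-ruling set, is an independent set that dominates every node. We show that the randomized complexity of MIS on $n$-node trees in the LOCAL model is $\Theta(\sqrt{\log n/\log\log\log n})$. This resolves Open Problem 11.15 in the book of Barenboim and Elkin. It improves both the $\Omega(\sqrt{\log n/\log\log n})$ lower bound of Balliu, Ghaffari, Kuhn and Olivetti and the $O(\sqrt{\log n/\log\log^* n})$ upper bound of Khoury and Schild. We also determine the dependence on the maximum degree $\Delta$. An MIS of any graph of girth at least $5$ can be computed in $O(\log\Delta/\log\log\log\Delta)+\operatorname{poly}\log\log n$ rounds, and the first term is optimal even on trees.

## 1 Introduction

An independent set is a $\beta$-ruling set if every node is within distance $\beta$ of it. Baumecker, Maus and Uitto [BMU25] showed that $2$-ruling sets of trees can be computed in $O(\log\log n)$ rounds. They also revisited the first sublogarithmic randomized algorithm for the case $\beta=1$, the MIS problem on trees [LW11].

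The complexity of that case has remained open. Barenboim and Elkin [BE13, Open Problem 11.15] asked to determine it and conjectured $\Theta(\sqrt{\log n})$. Ghaffari [Gha16] proved the conjectured upper bound. Balliu, Ghaffari, Kuhn and Olivetti [BGKO22] proved a lower bound of $\Omega(\sqrt{\log n/\log\log n})$. Khoury and Schild [KS25a] then refuted the conjecture with an $O(\sqrt{\log n/\log\log^* n})$-round algorithm. We show that the answer lies strictly between the last two bounds.

### 1.1 Our Contributions

We work in the LOCAL model [Lin92]. The $n$ nodes have distinct identifiers and private random bits, and they know $n$ and a bound $\Delta$ on the maximum degree. In each synchronous round, neighbors exchange messages of any size.

**Theorem 1.** *The randomized complexity of computing an MIS of an $n$-node tree w.h.p. is $\Theta\big(\sqrt{\log n/\log\log\log n}\big)$ rounds.*

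The lower bound holds in the following stronger form.

**Theorem 2.** *There is a constant $c>0$ such that, for all sufficiently large $n$ and $\Delta$, some $n$-node tree of maximum degree at most $\Delta$ has the following property. For every randomized algorithm that runs for at most*
$$c\cdot\min\left\{\frac{\log\Delta}{\log\log\log\Delta},\ \sqrt{\frac{\log n}{\log\log\log n}}\right\}$$
*rounds, there is an assignment of the identifiers $1,\dots,n$ on which it outputs an MIS with probability at most $\exp(-n^{1/11})$. This holds even with shared randomness.*

The bound of [BGKO22] has double logarithms in both denominators, which it inherits from the construction of Kuhn, Moscibroda and Wattenhofer (KMW) [KMW16].

The matching algorithm only needs the graph to have no triangles and no $4$-cycles.

**Theorem 3.** *In graphs of girth at least $5$, an MIS can be computed w.h.p. in $O(\log\Delta/\log\log\log\Delta)+\operatorname{poly}\log\log n$ rounds.*

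The best previous bound was $O(\log\Delta/\log\log^*\Delta)+\operatorname{poly}\log\log n$, and it required girth at least $7$ [KS25a]. The three theorems immediately give a tight bound in both parameters.

**Corollary 4.** *There is a constant $C$ such that, whenever $\log\Delta\ge(\log\log n)^C$, the randomized complexity of MIS on trees is $\Theta\big(\min\{\log\Delta/\log\log\log\Delta,\ \sqrt{\log n/\log\log\log n}\}\big)$.*

### 1.2 Technical Overview

**The lower bound, first attempt: regular trees.** Reveal the random bits around a node layer by layer. The node *declares* at the first radius at which its conditional probability of joining exceeds $1/\operatorname{poly}\log\Delta$. Before that radius it is too unpredictable for its neighbors to avoid. Afterwards its output has little entropy left, so it can avoid only a few of them.

As a result, the nodes that declare at any one radius contribute density $O(\log\log\Delta/\Delta)$ to the independent set. A local algorithm needs density $\Omega(\log\Delta/\Delta)$ to dominate the tree. This gives $\Omega(\log\Delta/\log\log\Delta)$ rounds, which only matches the known bound.

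**The lower bound, second attempt: hidden types.** Our tree has $m$ types of nodes, whose degree scales decrease by a factor $R=\Theta(\log^2m)$ from one type to the next. Hence $\log\Delta=\Theta(m\log\log m)$, which is the source of the triple logarithm. Each round reveals only one more type.

A node $v$ of the last type must be dominated by its neighbors. Each earlier type has about $R$ times more neighbors among itself than $v$ has in it. So one type declaring at one radius helps $v$ very little. The algorithm could try to use many types at many radii. We show that it must then use them essentially in order, which leaves $v$ with only $O(m)=o(\log\Delta)$ selected neighbors in expectation.

**The algorithm.** We first compute a deterministic *schedule* of marking probabilities, which change by a factor $J\approx(\log\log\Delta)^{1/3}$ per step. Executing every step $J^2$ times would remove nodes quickly enough to reduce the degree by a factor $J^{\Omega(1)}$ per step. These repetitions are too slow to run sequentially.

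We therefore cut the schedule into blocks of $J$ steps. Using $O(1)$ rounds per block, we select a superset of the nodes that the block will mark, with no edges between the supersets of different blocks. All blocks then run in parallel. Many nodes are excluded unnecessarily by this separation, and the others compensate by raising their probabilities.

### 1.3 Related Work

**Lower bounds.** Khoury and Schild proved that maximal matching on trees needs $\Omega(\sqrt{\log n})$ rounds [KS25b], and that MIS on general graphs needs $\Omega(\log n/\log\log n)$ rounds [KS26].

The latter paper is the closest to ours in technique. It replaces the nodes of a $D$-regular high-girth graph by large cliques, and shows that $r$ rounds occupy a clique with probability $O(r\log D/D)$. Its proof divides an entropy budget among branches and tracks the square root of a conflict probability. Our Lemma 6 uses the same two devices, and the first attempt above is an analogue of their occupancy bound. Their instances are far from trees. Our gain over [BGKO22] comes from the typed tree and the ordering constraint in Lemma 9(b). Hiding degree scales behind isomorphic views goes back to [KMW16].

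**Entropy inequalities.** Lemma 7 and the second half of the proof of Lemma 6 are versions, for irregular trees, of known entropy inequalities for factors of i.i.d. processes [BGH19]. Proving such inequalities by revealing labels gradually is the method of [CHV20].

**Randomized algorithms.** General graphs admit $O(\log n)$-round algorithms [Lub86, ABI86]. Our schedule adapts the desire levels of [Gha16], with a large step size as in [BCGS17]. Letting later candidates avoid earlier ones at the price of oversampling is the idea behind [KS25a]. Rescaling the weights of surviving candidates is standard in the coloring of triangle-free graphs [Joh96]. As in [BMU25], we make the children of a node independent by keeping that node passive.

**Deterministic algorithms.** The deterministic complexity of MIS on trees is $\Theta(\log n/\log\log n)$ [BE10, BBKO22].

## 2 Preliminaries & Notation

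We write $N(v)$ for the neighbors of $v$, $N[v]=N(v)\cup\{v\}$, and $B_s(v)$ for the nodes within distance $s$ of $v$. A set *dominates* $v$ if it meets $N[v]$. In asymptotic bounds, $\log x$ means $\max\{1,\ln x\}$. W.h.p. means with probability at least $1-n^{-c}$ for any desired constant $c$.

Entropy $H$, mutual information $I$ and divergence $\mathrm{KL}$ use natural logarithms. We need four standard facts.

- An indicator of mean $p$ has entropy at most $p\ln(e/p)$.
- $\mathrm{KL}(\mathrm{Ber}(f)\,\|\,\mathrm{Ber}(p))\ge(\sqrt f-\sqrt p)^2$.
- If $P(A)=0$, then $\mathrm{KL}(P\|P')\ge-\ln(1-P'(A))\ge P'(A)$.
- $|P(A)-P'(A)|\le\sqrt{\mathrm{KL}(P\|P')/2}$ (Pinsker's inequality).

In Section 3 the nodes carry i.i.d. labels, and a finite set of nodes also stands for the tuple of its labels. For disjoint sets $U,U',W$ and a finite-valued $Y$, independence gives
$$I(Y;U\mid W)\le I(Y,U';U\mid W)=I(Y;U\mid W\cup U').\tag{1}$$
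By (1) and the chain rule, disjoint sets $U_1,\dots,U_d,W$ satisfy
$$\sum_{i}I(Y_i;U_i\mid W)\le I(Y_1,\dots,Y_d;\,U_1\cup\dots\cup U_d\mid W).\tag{2}$$

An *$r$-rule* on a tree computes $X_v\in\{0,1\}$ at every node $v$ by one measurable function of the isomorphism class of the labelled rooted ball $B_r(v)$. The rule is *independent* if $X_uX_v=0$ on every edge $uv$.

## 3 The Lower Bound on Trees

This section proves Theorem 2. The main work is the following statement about an infinite tree.

**Lemma 5 (Survival Lemma).** *Let $m$ be sufficiently large and $r=m-2$. There is an infinite tree $\mathcal T$ of maximum degree at most $\Delta_m=\exp(O(m\log\log m))$ with a node $v_0$ such that every independent $r$-rule leaves $v_0$ undominated with probability at least $e^{-261m}$.*

**Outline.** Section 3.1 proves two inequalities that hold on every tree. Section 3.2 constructs $\mathcal T$. Section 3.3 bounds how often each type is selected. Sections 3.4 and 3.5 deduce Lemma 5 and Theorem 2.

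### 3.1 Information Across Edges

Consider a locally finite tree, and let $Y_v$ be an indicator determined by the labels of $B_r(v)$. For $u\in N(v)$ define
$$p_s(v)=\mathbb P[Y_v=1\mid B_s(v)],\qquad H_s(v)=H(Y_v\mid B_s(v)),$$
$$\alpha_s(v,u)=I\big(Y_v;\,B_s(u)\setminus B_s(v)\mid B_s(v)\big).$$
Note that $H_r(v)=0$. The sets $B_s(u)\setminus B_s(v)$, for $u\in N(v)$, partition $B_{s+1}(v)\setminus B_s(v)$. So (2) gives
$$\sum_{u\in N(v)}\alpha_s(v,u)\le H_s(v)-H_{s+1}(v).\tag{3}$$

For an edge $uv$ let $E_s=B_s(u)\cup B_s(v)$. In a tree, $E_s=B_{s+1}(u)\cap B_{s+1}(v)$. The chain rule gives
$$I\big(Y_v;\,B_{s+1}(v)\setminus E_s\mid E_s\big)=H_s(v)-H_{s+1}(v)-\alpha_s(v,u).\tag{4}$$

Fix $\varepsilon\in(0,1)$. For $0\le t\le r$ define the *cost*
$$c_t(v,u)=4\varepsilon t\sum_{0\le s<t}\alpha_s(v,u)+2\sum_{t\le s<r}\alpha_s(v,u).$$
By (3), the costs of a node obey the budget
$$\sum_{u\in N(v)}c_t(v,u)\le4\varepsilon t\,H(Y_v)+2H_t(v).\tag{5}$$

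**Lemma 6 (Edge inequality).** *Let $uv$ be an edge with $Y_uY_v=0$. Suppose that $p_s(u),p_s(v)\le\varepsilon$ almost surely for all $s<t$. Then*
$$\mathbb E[Y_u]\,\mathbb E[Y_v]\le c_t(u,v)+c_t(v,u).$$

*Proof.* Let $C_s=\mathbb E[p_s(u)p_s(v)]$ and $\bar\alpha_s=\alpha_s(u,v)+\alpha_s(v,u)$. The labels of $u$ and $v$ are independent, so $C_0=\mathbb E[Y_u]\mathbb E[Y_v]$.

**Radii below $t$.** Fix $s<t$. Write $p=p_s(v)$, $q=p_s(u)$, $f=\mathbb P[Y_v=1\mid E_s]$ and $g=\mathbb P[Y_u=1\mid E_s]$. Given $E_s$, the variables $p_{s+1}(v)$ and $p_{s+1}(u)$ are independent with means $f$ and $g$. Hence $C_{s+1}=\mathbb E[fg]$. Moreover,
$$\alpha_s(v,u)=\mathbb E\,\mathrm{KL}(\mathrm{Ber}(f)\|\mathrm{Ber}(p))\ge\mathbb E(\sqrt f-\sqrt p)^2,$$
and likewise $\alpha_s(u,v)\ge\mathbb E(\sqrt g-\sqrt q)^2$.

Put $f'=\min\{f,p\}$ and $g'=\min\{g,q\}$. Since $q,f'\le\varepsilon$,
$$\begin{aligned}\sqrt{pq}&=\sqrt{f'g'}+\sqrt q\,(\sqrt p-\sqrt{f'})+\sqrt{f'}\,(\sqrt q-\sqrt{g'})\\&\le\sqrt{fg}+\sqrt\varepsilon\,|\sqrt p-\sqrt f|+\sqrt\varepsilon\,|\sqrt q-\sqrt g|.\end{aligned}$$
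Taking $L^2$ norms gives $\sqrt{C_s}\le\sqrt{C_{s+1}}+\sqrt{\varepsilon\alpha_s(v,u)}+\sqrt{\varepsilon\alpha_s(u,v)}$. Sum over $s<t$ and apply Cauchy–Schwarz to get $\sqrt{C_0}\le\sqrt{C_t}+\big(2\varepsilon t\sum_{s<t}\bar\alpha_s\big)^{1/2}$. Therefore
$$C_0\le2C_t+4\varepsilon t\sum_{s<t}\bar\alpha_s.\tag{6}$$

**Radii from $t$ on.** Let $\Gamma_s=H_s(u)+H_s(v)-H(Y_u,Y_v\mid E_s)$. This is the expected divergence of the law of $(Y_u,Y_v)$ given $E_s$ from $\mathrm{Ber}(p_s(u))\otimes\mathrm{Ber}(p_s(v))$. The first law gives no mass to $(1,1)$, so $\Gamma_t\ge C_t$. Also $\Gamma_r=0$.

The set $E_{s+1}\setminus E_s$ is the disjoint union of $B_{s+1}(u)\setminus E_s$ and $B_{s+1}(v)\setminus E_s$. By (2) and (4),
$$H(Y_u,Y_v\mid E_s)-H(Y_u,Y_v\mid E_{s+1})\ge H_s(u)-H_{s+1}(u)+H_s(v)-H_{s+1}(v)-\bar\alpha_s.$$
That is, $\Gamma_s-\Gamma_{s+1}\le\bar\alpha_s$. Hence $C_t\le\sum_{t\le s<r}\bar\alpha_s$, and (6) completes the proof. ∎

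**Lemma 7 (Star inequality).** *For every node $v$, the tuple $Z=(Y_u)_{u\in N(v)}$ satisfies*
$$\sum_{u\in N(v)}H(Y_u)-H(Z)\le\sum_{u\in N(v)}\sum_{0\le s<r}\alpha_s(u,v).$$

*Proof.* By the chain rule and (2),
$$H(Z)\ge\sum_{s=0}^{r}I\big(Z;B_{s+1}(v)\setminus B_s(v)\mid B_s(v)\big)\ge\sum_{u\in N(v)}\sum_{s=0}^{r}I\big(Y_u;B_s(u)\setminus B_s(v)\mid B_s(v)\big).$$
Fix $u$. By (1), the term with $s=0$ is at least $H(Y_u)-H_0(u)$. For $s\ge1$ we have $B_s(u)\setminus B_s(v)=B_s(u)\setminus E_{s-1}$ and $E_{s-1}\subseteq B_s(v)$. By (1) and (4), the term is then at least $H_{s-1}(u)-H_s(u)-\alpha_{s-1}(u,v)$. The entropies telescope to $H(Y_u)$. ∎

### 3.2 The Hard Tree

Let
$$b=\lceil\ln m\rceil,\qquad R=4b^2,\qquad a_i=mR^{2m-i}\quad(1\le i\le m),\qquad\Delta_m=mR^{2m}.$$
Every node of $\mathcal T$ has a *type* in $\{1,\dots,m\}$, which is not part of the input of a rule. A node of type $j$ has exactly $D(j,i)$ neighbors of type $i$, where
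$$D(j,i)=\begin{cases}a_i&\text{if }i\le j-2,\\ a_{j-1}-b^2a_j-(m-j)a_j/m&\text{if }i=j-1,\\ a_j+b^2a_j&\text{if }i=j,\\ a_i+a_j/m&\text{if }i>j.\end{cases}$$
All entries are integers and are at least $a_m=mR^m$. Every row $j\ge2$ sums to $\sum_ia_i$. Row $1$ sums to at most $(4/3+b^2+1)a_1\le\Delta_m$. So all degrees are at most $\Delta_m$.

We grow $\mathcal T$ from a root $v_0$ of type $m$, giving each node the neighbors that it still lacks as children. This is possible because all entries are positive. The type-preserving automorphisms act transitively on each type. Those that fix a node act transitively on its neighbors of each type.

**Lemma 8.** *Nodes of types $m-1$ and $m$ have isomorphic balls of radius $r$, ignoring types.*

*Proof.* Let $\mathcal P_s$ be the partition of the types into $\{1\},\dots,\{s\},\{s+1,\dots,m\}$. For $s\ge1$, two types in one class of $\mathcal P_s$ have equally many neighbors in each class of $\mathcal P_{s-1}$. Indeed, all types $j>s$ have the same degree, and they have $D(j,i)=a_i$ for $i\le s-1$.

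The two roots lie in one class of $\mathcal P_r$. We match the balls level by level, so that matched nodes at depth $h$ lie in one class of $\mathcal P_{r-h}$. For $h<r$, two matched nodes have equally many neighbors in each class of $\mathcal P_{r-h-1}$. Their parents, if any, lie in a common class of that partition. So their children can be matched class by class. ∎

### 3.3 Bounding the Selected Mass

Fix an independent $r$-rule $X$ on $\mathcal T$ and set $\varepsilon=m^{-3}$. The *declaration time* $\tau_v$ is the least $s$ with $\mathbb P[X_v=1\mid B_s(v)]>\varepsilon$, or $\infty$ if there is none. If $X_v=1$, then $\tau_v\le r$. Define
$$X_v^{=t}=X_v\mathbf 1[\tau_v=t],\qquad X_v^{\ge t}=X_v\mathbf 1[\tau_v\ge t].$$

Both indicators have conditional mean at most $\varepsilon$ given $B_s(v)$, for every $s<t$. This is because they are at most $X_v$, and they vanish whenever the conditional mean of $X_v$ exceeds $\varepsilon$. So Lemma 6 applies on every edge, with either indicator at either end. Both indicators are invariant under the automorphisms fixing $v$. Hence $c_t(v,u)$ is the same for all neighbors $u$ of a given type.

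For a node $v$ of type $j$ and $0\le t\le r$, the *mass* of the *cell* $(j,t)$ is
$$\mu(j,t)=a_j\,\mathbb E[X_v^{=t}].$$
A cell is *heavy* if its mass is at least $1/m$.

**Lemma 9.** *Every heavy cell $(j,t)$ satisfies*

*(a) $\mu(j,t)\le14/b$, and*

*(b) $\sum_{i\le j-b}\sum_{t'\ge t}\mu(i,t')\le15b$.*

*Proof.* For large $m$ we have $\ln(em\Delta_m)\le m^2$. So an indicator of mean $\rho\ge1/(m\Delta_m)$ has entropy at most $m^2\rho$.

Let $v$ have type $j$, and take $Y_v=X_v^{=t}$. Its mean $\rho$ is at least $1/(ma_j)$. The variable $p_t(v)$ equals $\mathbf 1[\tau_v=t]\cdot\mathbb P[X_v=1\mid B_t(v)]$, so it is either $0$ or larger than $\varepsilon$. Thus $H_t(v)\le\rho\ln(e/\varepsilon)$, and (5) gives
$$\sum_{u\in N(v)}c_t(v,u)\le4\rho+2\rho(1+3\ln m)\le7b\rho.\tag{7}$$

**Property (a).** Apply Lemma 6 to $v$ and a neighbor $u$ of type $j$, with $Y_u=X_u^{=t}$. By (7) and symmetry, $\rho^2\le14b\rho/D(j,j)$. Since $D(j,j)\ge b^2a_j$, we get $a_j\rho\le14/b$.

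**Property (b).** Let $u$ be a neighbor of $v$ of type $i\le j-b$. Take $Y_u=X_u^{\ge t}$ and call its mean $\rho'_i$. The sum in (b) equals $\sum_{i\le j-b}a_i\rho'_i$. The types with $a_i\rho'_i<1/m$ contribute at most $1$ in total.

For any other type, (5) shows that the costs of $u$ sum to at most $3H(Y_u)\le3m^2\rho'_i$. The node $u$ has $D(i,j)\ge a_i/m\ge R^ba_j/m$ neighbors of type $j$. Therefore
$$c_t(u,v)\le\frac{3m^3\rho'_i}{R^ba_j}\le\frac{3m^4}{R^b}\,\rho\rho'_i\le\frac{\rho\rho'_i}{2},$$
where we used $R^b\ge m^{\ln R}\ge6m^4$ for large $m$.

Lemma 6 now gives $\rho'_i\le2c_t(v,u)/\rho$. The node $v$ has exactly $a_i$ neighbors of type $i$. Summing over these neighbors and using (7), we see that these types contribute at most $14b$. ∎

**Lemma 10.** *The total mass of all cells is at most $130m$.*

*Proof.* There are at most $m^2$ cells, so those that are not heavy have total mass at most $m$.

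Assign the cell $(j,t)$ to the *tile* $(\lfloor j/b\rfloor,\lfloor t/b\rfloor)$. Group the tiles $(x,y)$ into diagonals according to $x+y$. There are at most $3m/b$ diagonals.

Consider a diagonal that contains a heavy cell. Choose a heavy cell $(j,t)$ on it whose tile $(x,y)$ has the largest $x$. By Lemma 9(a), the heavy cells of the tiles $(x,y)$ and $(x-1,y+1)$ have mass at most $2b^2\cdot14/b=28b$. Every other heavy cell $(i,t')$ on the diagonal has $i\le j-b$ and $t'\ge t$. By Lemma 9(b), these cells have mass at most $15b$.

The total mass is thus at most $m+43b\cdot3m/b=130m$. ∎

### 3.4 Proof of the Survival Lemma (Lemma 5)

*Proof.* Let $\rho_i$ be the mean of $X$ at a node of type $i$. Lemma 10 says that $\sum_ia_i\rho_i\le130m$. In particular, $\rho_i\le130R^{-m}\le1/2$ for all $i$.

Lemma 8 gives $\rho_{m-1}=\rho_m$, and we have $D(m,m-1)+D(m,m)=a_{m-1}+a_m$. Hence
$$\lambda:=\sum_{u\in N(v_0)}\mathbb E[X_u]=\sum_ia_i\rho_i\le130m.$$

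Let $P$ be the law of $(X_u)_{u\in N(v_0)}$, and let $P'$ be the product of its marginals. Under $P'$, the all-zero vector has probability at least $e^{-2\lambda}\ge e^{-260m}$.

Apply Lemma 7 with $Y=X$. Its left-hand side is $\mathrm{KL}(P\|P')$. Each $u\in N(v_0)$ has at least $a_m$ neighbors of type $m$. By (3) and symmetry, $\sum_s\alpha_s(u,v_0)\le H(X_u)/a_m$. By concavity of entropy,
$$\sum_{u\in N(v_0)}H(X_u)\le\lambda\ln(e\Delta_m/\lambda)\le130m^3.$$
So $\mathrm{KL}(P\|P')\le130m^2R^{-m}$.

By Pinsker's inequality, $v_0$ is undominated with probability at least
$$e^{-260m}-9mR^{-m/2}-\rho_m.$$
Since $R\to\infty$ with $m$, this is at least $e^{-261m}$ for large $m$. ∎

### 3.5 Proof of Theorem 2

*Proof.* Let $\Lambda$ be the minimum in the theorem, and let $m=\lfloor2c\Lambda\rfloor$ and $r=m-2$. Recall that $\ln\Delta_m=O(m\log\log m)$. So for small $c$ we have $\Delta_m\le\Delta$ and $\Delta_m^m\le n^{1/10}$. Consider an algorithm $\mathcal A$ with at most $c\Lambda\le m-4$ rounds.

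**The instance.** Take $\ell=\lfloor n^{1/10}\rfloor$ copies of the ball $B_{r+1}(v_0)$ of $\mathcal T$. Together they have at most $n^{1/5}$ nodes. Arrange the remaining nodes in a path, and attach one deepest leaf of each copy to its own node of the path. The result is an $n$-node tree of maximum degree at most $\Delta$. Each copy is exactly the ball of radius $r+1$ around its center.

Label each node of the copies independently with a uniform identifier from $\{1,\dots,n\}$ and a random tape. With probability at least $1/2$, these identifiers are distinct. In that case, give the unused identifiers to the path in increasing order. Number the ports of each node by the identifiers of its neighbors.

**The rule.** Fix the shared randomness, if any. The output of $\mathcal A$ at $v$ is a function $A_v$ of the labelled ball $B_{r-1}(v)$. Set $A_v=0$ on balls that repeat an identifier or on which $\mathcal A$ is undefined. Then
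$$X_v=A_v\prod_{u\in N(v)}(1-A_u)$$
is an independent $r$-rule. If the identifiers are distinct and $\mathcal A$ outputs an MIS, then $X=A$, so $X$ dominates all $\ell$ centers.

**Success probability.** Whether $X$ dominates a center depends only on the labels of its copy, and this event has the same probability as in $\mathcal T$. By Lemma 5, all centers are dominated with probability at most $(1-e^{-261m})^\ell$. This holds for every value of the shared randomness.

Hence, on some assignment of distinct identifiers, $\mathcal A$ succeeds with probability at most $2(1-e^{-261m})^\ell$. As $m=o(\log n)$, this is at most $\exp(-n^{1/11})$. ∎

## 4 MIS in High-Girth Graphs

This section proves Theorem 3 and completes the proof of Theorem 1. The algorithm repeats one degree reduction. For a current degree bound $\Delta\le n$ with $\ln\Delta\ge(\ln\ln n)^5$, set
$$J=\lfloor(\ln\ln\Delta)^{1/3}\rfloor,\quad T=\lceil(\ln\Delta)^{1/4}\rceil,\quad Q=J^{JT},\quad k=J^2,\quad K=e^{4k+2}.$$
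We assume throughout that $n$ is large. We will use that $K=(\ln\Delta)^{o(1)}$, that $Q$ and $\ln n$ are $\Delta^{o(1)}$, and that $T$ and $\ln n$ are $Q^{o(1)}$.

**Lemma 11 (Degree Reduction Lemma).** *Let $G$ have girth at least $5$ and maximum degree at most $\Delta$. In $O(JT)$ rounds one can compute an independent set such that, w.h.p., the undominated nodes induce a graph of maximum degree at most $\Delta/\sqrt Q$.*

### 4.1 The Schedule

The schedule has $10JT$ *steps*, divided into $10T$ *blocks* of $J$ consecutive steps. It assigns a weight $z_s(v)$ and a *gain* $g_s(v)$ to each node in each step.

> **Algorithm 1 (Schedule).** Start with $p_1(v)=1/\Delta$. In step $s$, each node $v$ does the following.
> 1. Compute $d_s(v)=\sum_{u\in N(v)}p_s(u)$.
> 2. Be *light* if (i) $d_s(v)\le1$, (ii) its gains in the earlier steps of this block sum to less than $1$, and (iii) its gains in all earlier steps sum to less than $T$.
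> 3. If light, set $z_s(v)=p_s(v)$ and $p_{s+1}(v)=\min\{Jp_s(v),Q/\Delta\}$. Otherwise set $z_s(v)=0$ and $p_{s+1}(v)=p_s(v)/J$.
> 4. Compute $g_s(v)=\sum_{u\in N(v)}z_s(u)$.

Note that $z_s(v)\le Q/\Delta$ and $g_s(v)\le d_s(v)\le Q$. A node is *rich* if $\sum_sg_s(v)\ge T$, and *poor* otherwise.

**Lemma 12.** *Every poor node has fewer than $T\Delta/Q$ poor neighbors.*

*Proof.* It suffices to show that every poor node $v$ has $z_s(v)=Q/\Delta$ in some step, because then a node with $T\Delta/Q$ poor neighbors is rich.

For a poor node, (iii) never fails. Condition (ii) fails in fewer than $T$ blocks, hence in at most $JT$ steps. We have $d_1(v)\le1$ and $d_{s+1}(v)\le d_s(v)/J+Jg_s(v)$. Summing gives $\sum_sd_s(v)\le2(1+JT)$, so (i) fails in at most $2+2JT$ steps.

Thus $v$ is light in at least $6JT$ steps, and not light in at most $4JT$ steps. The value $\Delta p_s(v)$ is always an integer power of $J$. If $p_s(v)<Q/\Delta$ in every light step, then every light step multiplies it by $J$. Its final value would be at least $J^{2JT}/\Delta>Q/\Delta$, a contradiction. ∎

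Replace each step by $k$ identical *trials*. There are $M=10kJT$ trials, with $kJ$ in each block. We write $z_\sigma$ and $g_\sigma$ for the weights and gains of trial $\sigma$. A rich node has $\sum_\sigma g_\sigma(v)\ge kT$. By (i)–(iii), if $z_\sigma(v)>0$, then
$$g_\sigma(v)\le1,\qquad\sum_{\substack{\sigma'<\sigma\\\text{in the block of }\sigma}}g_{\sigma'}(v)\le2k,\qquad\sum_{\substack{\sigma'\text{ in}\\\text{earlier blocks}}}g_{\sigma'}(v)\le kT.\tag{8}$$

### 4.2 Running All Blocks in Parallel

We use one operation on a vector $x$ of nonnegative *multipliers*. Suppose that each node $u$ *fires* independently with a probability $\pi(u)$ known to $u$. The *update* of $x$ is
$$x'(v)=\begin{cases}0&\text{if a neighbor of }v\text{ fires},\\ x(v)\big/\prod_{u\in N(v)}(1-\pi(u))&\text{otherwise}.\end{cases}$$
An update takes one round.

> **Algorithm 2 (Execution).**
> 1. Each node $v$ is *sampled* with probability $\Delta^{-4/5}$. Set $x_1(v)=\Delta^{4/5}$ if $v$ is sampled, and $x_1(v)=0$ otherwise. Draw independent uniform values $\xi_\sigma(v)\in[0,1)$ for all trials $\sigma$.
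> 2. For the blocks $t=1,\dots,10T$ **in sequence**: node $v$ *announces* if $\xi_\sigma(v)<Kx_t(v)z_\sigma(v)$ for some trial $\sigma$ of block $t$. Let $x_{t+1}$ be the update of $x_t$ in which the announcing nodes fire.
> 3. For all blocks $t$ **in parallel**: set $y_\sigma=x_t$ for the first trial $\sigma$ of the block, and process its trials in order.
>    - Node $v$ is *marked* in trial $\sigma$ if $\xi_\sigma(v)<\min\{y_\sigma(v),Kx_t(v)\}\,z_\sigma(v)$.
>    - A marked node joins $S$ if no neighbor is marked in the same trial.
>    - If the block has another trial, let $y_{\sigma+1}$ be the update of $y_\sigma$ in which the marked nodes fire.

Each firing probability is taken over the values $\xi$ in the corresponding test, with the multipliers held fixed. The vector $x_t$ depends only on the sampling and on the values $\xi$ of earlier blocks. The vector $y_\sigma$ depends only on the sampling and on the values $\xi$ of earlier trials. Conditioned on this information, the nodes do fire independently with these probabilities.

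The set $S$ is always independent. Two neighbors cannot join in the same trial. A node that joins is marked, so its neighbors have multiplier $0$ for the rest of its block. It has also announced, so its neighbors have multiplier $0$ in all later blocks.

We now show that the multipliers preserve the scheduled gains. Each multiplier vector arises from $x_1$ through a chain of updates. Its *ancestors* are the earlier vectors of this chain. Its *depth* is their number plus one, which is at most $M$. The vector $x_t$ *serves* the trials of blocks $t,t+1,\dots$. The vector $y_\sigma$ serves the trials $\sigma'\ge\sigma$ of its own block.

Let $\delta=\Delta^{-1/15}$. A vector $x$ of depth $h$ is *accurate* if every node $v$ satisfies one of the following.

- **(A)** For every trial $\sigma$ served by $x$, we have $\big|\sum_{u\in N(v)}x(u)z_\sigma(u)-g_\sigma(v)\big|\le h\delta$.
- **(B)** The node $v$ is sampled, and $x$ vanishes on $N(v)$.

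In both cases, the sum in (A) is at most $g_\sigma(v)+M\delta$.

**Claim 13.** *Suppose that all ancestors of $x$ are accurate, that $x$ serves $\sigma$, and that $z_\sigma(u)>0$.*

*(a) If $x=x_t$, then $x(u)\le\Delta^{4/5}e^{2K(kT+1)}$.*

*(b) If $x=y_{\sigma'}$ belongs to block $t$, then $x(u)\le Kx_t(u)$.*

*Consequently, all products $x(u)z_\sigma(u)$ with $\sigma$ served by $x$, and all firing probabilities computed from $x$, are at most $\Delta^{-1/6}$.*

*Proof.* The last sentence follows from (a) and (b), because
$$kJK\cdot\Delta^{4/5}e^{2K(kT+1)}\cdot Q/\Delta=\Delta^{-1/5+o(1)}.$$

We prove (a) and (b) by induction on the depth. By the induction hypothesis, all firing probabilities in the chain leading to $x$ are at most $1/2$. So each update multiplies the value at $u$ by at most $\exp\big(2\sum_{w\in N(u)}\pi(w)\big)$.

For the announcements of a block, accuracy bounds $\sum_{w\in N(u)}\pi(w)$ by $K\sum_{\sigma''}(g_{\sigma''}(u)+M\delta)$, where $\sigma''$ ranges over that block. By (8) and $M^2\delta\le1$, the blocks before $t$ contribute at most $K(kT+1)$ in total. This proves (a).

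For the marks of a trial $\sigma''$, the same sum is at most $g_{\sigma''}(u)+M\delta$. By (8), the trials of block $t$ before $\sigma'$ contribute at most $2k+1$. Since $e^{2(2k+1)}=K$, this proves (b). ∎

**Lemma 14.** *W.h.p., every node has at most $2\Delta^{1/5}$ sampled neighbors, and all multiplier vectors are accurate.*

*Proof.* The first statement follows from Bernstein's inequality (Appendix B). The same inequality gives the following bound.

$(*)$ A sum of independent variables in $[0,\Delta^{-1/6}]$ with mean at most $2Q$ is within $\delta/2$ of its mean, except with probability $\exp(-\Delta^{1/30-o(1)})=n^{-\omega(1)}$.

The terms $x_1(u)z_\sigma(u)$ are independent with means $z_\sigma(u)$. By $(*)$, the vector $x_1$ is accurate w.h.p.

Now let $x'$ be an update of $x$. Condition on the randomness that precedes this update in its chain, and suppose that $x$ and its ancestors are accurate. Fix a node $v$. If $v$ satisfies (B) for $x$, it does so for $x'$. If $v$ fires, then it is sampled, and it satisfies (B) for $x'$.

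Otherwise, $v$ satisfies (A) for $x$, and we condition on $v$ not firing. The sets $N(u)\setminus\{v\}$, for $u\in N(v)$, are disjoint because there are no $4$-cycles. So the values $x'(u)$ are independent, with means $x(u)/(1-\pi(v))$.

Let $\sigma$ be served by $x'$. The mean of $\sum_{u\in N(v)}x'(u)z_\sigma(u)$ differs from $\sum_{u\in N(v)}x(u)z_\sigma(u)$ by at most $2\Delta^{-1/6}(Q+1)\le\delta/2$. By Claim 13, each term is at most $\Delta^{-1/6}$. So $(*)$ gives (A) for $x'$. A union bound over all nodes, trials and vectors finishes the proof. ∎

**Lemma 15.** *W.h.p., every node $w$ has at most $2\Delta/Q$ rich neighbors that $S$ does not dominate.*

*Proof.* Call a rich, unsampled neighbor $v$ of $w$ *waiting after $\sigma$* if no node of $N(v)\setminus\{w\}$ joins in trials $1,\dots,\sigma$. Define
$$\Psi_\sigma=\sum_{v\text{ waiting after }\sigma}\exp\Big(-\tfrac14\sum_{\sigma'>\sigma}g_{\sigma'}(v)\Big).$$
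Then $\Psi_0\le\Delta e^{-kT/4}$, and $\Psi_M$ counts the nodes that are waiting at the end.

Fix a trial $\sigma$, and condition on the sampling and on all $\xi_{\sigma'}$ with $\sigma'<\sigma$. Suppose that the bound on sampled neighbors holds and that $y_\sigma$ and its ancestors are accurate. These events are determined by the conditioning. By Claim 13, the nodes are marked independently with probabilities $\pi(u)=y_\sigma(u)z_\sigma(u)\le\Delta^{-1/6}$.

**Expectation.** If $\pi(u)>0$, then by (8) and accuracy, the marking probabilities in $N(u)$ sum to at most $1+M\delta$. So $u$ joins with probability at least $(e^{-1}-o(1))\pi(u)\ge\pi(u)/4$.

Let $v$ be waiting after $\sigma-1$. Being unsampled, it is never marked and it satisfies (A). The sets $N[u]\setminus\{v\}$, for $u\in N(v)$, are disjoint because the girth is at least $5$. So the neighbors of $v$ join independently, and $v$ keeps waiting with probability at most
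$$\exp\Big(-\tfrac14\big(g_\sigma(v)-M\delta-\Delta^{-1/6}\big)\Big)\le(1+M\delta)\,e^{-g_\sigma(v)/4}.$$
Hence $\mathbb E[\Psi_\sigma]\le\Psi_{\sigma-1}+M\delta\Delta$.

**Concentration.** The term of $v$ depends on the marks of the sampled nodes in $N(v)\setminus\{w\}$ and of their sampled neighbors. These are $O(\Delta^{2/5})$ marks. Each node other than $w$ is adjacent to at most one neighbor of $w$, so each mark affects $O(\Delta^{1/5})$ terms.

Thus $\Psi_\sigma$ is a sum of at most $\Delta$ terms in $[0,1]$, with a dependency graph of maximum degree $O(\Delta^{3/5})$. By Janson's inequality (Appendix B), it exceeds its mean by $\delta\Delta$ with probability at most $\exp(-\Omega(\delta^2\Delta^{2/5}))=n^{-\omega(1)}$.

By Lemma 14 and a union bound, w.h.p.
$$\Psi_M\le\Delta e^{-J^2T/4}+2M^2\delta\Delta\le\Delta/Q.$$
Every undominated rich neighbor of $w$ is sampled or is waiting at the end. There are at most $2\Delta^{1/5}\le\Delta/Q$ sampled neighbors. ∎

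### 4.3 Proof of the Degree Reduction Lemma (Lemma 11)

*Proof.* Run Algorithms 1 and 2, and remove all nodes dominated by $S$. Let $\Delta'=T\Delta/Q$. In one final trial, each remaining poor node marks itself with probability $1/(2\Delta')$, and joins if no neighbor is marked. The resulting set is independent.

**Runtime.** The schedule takes $O(JT)$ rounds. The announcements take $O(T)$ rounds, and the parallel trials take $O(kJ)=O(JT)$ rounds.

**Degree.** By Lemma 12, each remaining poor node joins with probability at least $1/(4\Delta')$. Suppose that $w$ has at least $\Delta'\ln^2n$ remaining poor neighbors. Then $w$ is rich by Lemma 12, so it is not marked in the final trial. As the girth is at least $5$, its neighbors join independently. So $w$ stays undominated with probability at most $e^{-(\ln^2n)/4}$.

Together with Lemma 15, this shows that w.h.p. all remaining degrees are at most $(2+T\ln^2n)\Delta/Q\le\Delta/\sqrt Q$. ∎

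### 4.4 Proofs of Theorems 3 and 1

We use Ghaffari's theorem: an MIS of any graph can be computed w.h.p. in $O(\log\Delta)+\operatorname{poly}\log\log n$ rounds ([Gha16, RG20]; see [GHMN26, Theorem 7] for a complete proof).

*Proof of Theorem 3.* Let $L$ be the natural logarithm of the current degree bound, and let $L_0$ be its initial value. While $L\ge(\ln\ln n)^5$, apply Lemma 11 and remove the dominated nodes. Then run Ghaffari's algorithm on the remaining graph.

**Correctness.** Each independent set is chosen among the nodes that are not yet dominated, and the last one is maximal there. So their union is an MIS.

**Runtime.** One application takes $O(JT)$ rounds and decreases $L$ by $\frac12JT\ln J$. This is $O(1/\log\log L)$ rounds per unit of decrease. The applications that start with $L\ge\sqrt{L_0}$ therefore take $O(L_0/\log\log L_0)$ rounds in total. The others take $O(\sqrt{L_0})$ rounds. The last call takes $\operatorname{poly}\log\log n$ rounds.

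**Error probability.** There are $O(\log n)$ calls, and each succeeds w.h.p. ∎

For trees, we first apply the degree reduction of Barenboim, Elkin, Pettie and Schneider. Appendix A proves the form that we need.

**Lemma 16 (cf. [BEPS16]).** *Let $d\ge\ln^2n$ be an integer. In a forest, one can compute in $O(1+\log n/\log d)$ rounds an independent set such that, w.h.p., the undominated nodes induce a forest of maximum degree less than $2d^3$.*

*Proof of Theorem 1.* The lower bound is Theorem 2 with $\Delta=n$. For the upper bound, let $d=\lceil\exp\sqrt{\ln n\cdot\ln\ln\ln n}\,\rceil$. Apply Lemma 16, and then Theorem 3 with $\Delta=2d^3$. Since $\log\log\log\Delta=\Theta(\log\log\log n)$, both parts take $O(\sqrt{\log n/\log\log\log n})$ rounds. ∎

## A Proof of Lemma 16

Let $W$ be the set of nodes of current degree at least $2d^3$. We give an $O(1)$-round iteration that w.h.p. multiplies $|W|$ by at most $3/d$. Repeating it proves the lemma. All counts below use that a forest has at most as many edges as nodes.

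At most $2|W|/d$ nodes of $W$ have $d$ or more neighbors in $W$. Each other node of $W$ selects $d^3$ neighbors outside $W$. Let $U$ be the set of selected nodes, so that $|U|\le d^3|W|$.

Call a node of $U$ *crowded* if it has at least $d^2$ neighbors in $U$. There are at most $2d|W|$ crowded nodes, and hence at most $3d|W|$ edges between them and $W$. So at most $6|W|/d^2$ nodes of $W$ have $d^3/2$ or more crowded neighbors.

Each uncrowded node of $U$ marks itself with probability $1/(2d^2)$, and joins if no neighbor is marked. It therefore joins with probability at least $1/(4d^2)$. We then remove all dominated nodes.

A node of $W$ is never marked, so its neighbors join independently. Apart from at most $(2/d+6/d^2)|W|\le3|W|/d$ exceptions, each node of $W$ has at least $d^3/2$ uncrowded neighbors in $U$. Such a node survives with probability at most $e^{-d/8}=n^{-\omega(1)}$. ∎

## B Concentration Inequalities

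**Bernstein's inequality.** Let $Z$ be a sum of independent variables in $[0,q]$, with mean $\mu$. For every $\theta>0$,
$$\mathbb P[|Z-\mu|\ge\theta]\le2\exp\Big(-\frac{\theta^2}{2q(\mu+\theta)}\Big).$$

**Janson's inequality [Jan04, Theorem 2.1].** Let $Z$ be a sum of $\ell$ variables in $[0,1]$, each a function of a subset of a family of independent variables. Suppose that each of these subsets meets at most $d$ of the others. For every $\theta>0$,
$$\mathbb P[Z\ge\mathbb E[Z]+\theta]\le\exp\Big(-\frac{2\theta^2}{(d+1)\ell}\Big).$$
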